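\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\bP}{\bar P}
\newcommand{\bL}{\bar{\mathcal L}}
\newcommand{\bG}{\bar G}
\newcommand{\bY}{\bar Y}
\newcommand{\hW}{\widehat W}
\newcommand{\Op}{O_\prec}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

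\begin{document}

\title{Weak localization for the two-dimensional random Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The scaling theory of localization predicts that the dimensionless conductivity $g$ of a weakly disordered planar system decreases with the length scale, with beta function $-1/(\pi g)$.

We prove this law for the Anderson model on $\Z^2$ with a Gaussian potential of small strength $\si$. At spectral resolution $\eta$, the conductivity equals a constant of order $\si^{-2}$ minus $\frac1{2\pi}\log\frac1\eta$, up to an error that vanishes with $\si$. This holds for all $\eta$ between $\exp(-\si^{-c})$ and a power of $\si$.

In the same range, the moments of the local density of states grow with Wegner's multifractal exponents $k(k-1)/(\pi g)$.
\end{abstract}

\section{Introduction}

The subject of this paper is the random Schr\"odinger operator
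\begin{equation}\label{model}
(H\psi)_x=(\Delta\psi)_x+\si\omega_x\psi_x,\qquad (\Delta\psi)_x=\sum_{|y-x|=1}\psi_y,\qquad x\in\Z^2,
\end{equation}
where the $\omega_x$ are independent standard normal variables and $\si$ is small.

For the one-dimensional version of \eqref{model}, Kritchevski, Valk\'o and Vir\'ag \cite{KVV} described the passage from extended to localized behavior by stochastic differential equations. They mention dimension two as the case in which even the expected answer was disputed.

The accepted physical answer is the scaling theory of \cite{AALR,GLK}. A wave in the plane first diffuses. Interference between time-reversed paths then lowers the conductivity by a universal amount each time the length scale is doubled. This effect is called \emph{weak localization}. It is the reason why dimension two is believed to be critical, and it underlies the predicted size of the localization length. We prove that it occurs for \eqref{model}, with the predicted constant.

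\subsection*{The conductivity}

Fix an energy $E\in(-4,4)\setminus\{0\}$ and set
\begin{equation}\label{defg}
g(\eta)=\eta^2\sum_{x\in\Z^2}|x|^2\,\E\big|(H-E-i\eta)^{-1}_{0x}\big|^2 .
\end{equation}
This is the Kubo--Greenwood conductivity at resolution $\eta$, in units of $e^2/h$. It is proportional to the diffusion constant at energy $E$ and time $1/\eta$.

Let $h(p)=2\cos p_1+2\cos p_2$ be the symbol of $\Delta$. Let $\nu_E$ be the probability measure on the curve $\{h=E\}$ whose density with respect to length is proportional to $1/|\nabla h|$. The classical (Drude) value of the conductivity is
\[
g_0=\si^{-2}\int 4\sin^2p_1\,d\nu_E(p).
\]

\begin{thm}[Weak localization]\label{t:main}
There are $c,C_0>0$ such that for all sufficiently small $\si$ and all
\begin{equation}\label{window}
\exp(-\si^{-c})\le\eta'\le\eta\le\si^{C_0}
\end{equation}
we have $g(\eta)=g_0\,(1+O(\si^{1/2}))$ and
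\begin{equation}\label{wl}
g(\eta')=g(\eta)-\frac1{2\pi}\log\frac{\eta}{\eta'}+O(\si^{1/4}).
\end{equation}
\end{thm}

The coefficient in \eqref{wl} depends on neither $E$ nor $\si$. The error is uniform over the window \eqref{window}, across which the correction grows to order $\si^{-c}$.

Scaling theory is usually phrased in terms of lengths. Let $R(\eta)$ be the root mean square of $|x|$ with respect to the weights $\E|(H-E-i\eta)^{-1}_{0x}|^2$.

\begin{cor}[The beta function]\label{c:beta}
In the range \eqref{window},
\[
\log\frac{g(\eta')}{g(\eta)}=-\frac1{\pi g(\eta)}\left(\log\frac{R(\eta')}{R(\eta)}+O(\si^{1/4})\right).
\]
\end{cor}

This is the integrated form of the equation $d\log g/d\log R=-1/(\pi g)$ of \cite{AALR,GLK}.

\subsection*{The local density of states}

A second prediction, due to Wegner \cite{We}, is that planar wave functions are weakly multifractal; see \cite{EM} for a survey. Put
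\[
\varrho(\eta)=\im (H-E-i\eta)^{-1}_{00},\qquad I_k(\eta)=\frac{\E\varrho(\eta)^k}{(\E\varrho(\eta))^k}.
\]

\begin{thm}[Multifractal exponents]\label{t:mf}
For every fixed real $k$, in the range \eqref{window},
\[
\log\frac{I_k(\eta')}{I_k(\eta)}=\frac{k(k-1)}{\pi g_0}\left(\log\frac{R(\eta')}{R(\eta)}+O(\si^{1/4})\right).
\]
\end{thm}

\begin{rem}
Extrapolating Corollary \ref{c:beta} until $g$ is of order one gives the conjectured localization length $\exp((\pi+o(1))g_0)$. We do not reach that scale. Our exponent $c$ is small, so in \eqref{window} the correction, though unbounded, stays much smaller than $g_0$. The proof also uses that the potential is Gaussian.
\end{rem}

\subsection*{Earlier work}

Diffusion slightly beyond the kinetic time $\si^{-2}$ was proved by Erd\H os, Salmhofer and Yau \cite{ESY} in dimension three and higher. Black, Drogin and Hern\'andez \cite{BDH} treated all dimensions $d\ge2$; in the plane their result reaches $\eta\approx\si^{2+2/13}$. For planar random band matrices, diffusion is known on much longer scales \cite{DYYY}, and recently on stretched exponential ones \cite{LY}. These works identify the leading term, the analogue of $g_0$. We know of no earlier rigorous derivation of the logarithmic correction for a two-dimensional random operator.

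On strips, transfer matrices have diffusion limits \cite{VV,BD} related to the DMPK equation, for which a constant correction of the same origin is classical. The preprint \cite{OA} announces pure point spectrum on $\Z^2$ for uniformly distributed potentials of any strength. We do not use it.

Like \cite{KVV}, we study a stochastic differential equation. Here time is the variance of the potential, and the unknown is the resolvent along a characteristic, as in \cite{vSW,YY,DYYY}. The role of the $\ell^4$ norm of the rows of the resolvent comes from \cite{BDH}. Closing the flow with operator norm bounds at the level of two resolvents is also the strategy of \cite{LY}. Comparing a random Laplacian with a reference Laplacian through a matrix martingale is an idea from \cite{KS}.

The main new ingredient is the evaluation of sums of products of four resolvent entries, which is what produces the constant $1/2\pi$.

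\medskip

Section \ref{s:flow} sets up the flow and states three a priori estimates. Section \ref{s:loop} deduces the theorems from them. The estimates are proved in Sections \ref{s:kernel} and \ref{s:range}. The Appendix (Section \ref{s:app}) treats the free resolvent and a martingale inequality.

\section{The resolvent flow}\label{s:flow}

\subsection*{Conventions}

Constants in $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on $E$, and in Theorem \ref{t:mf} also on $k$. Fix a small absolute constant $\eps>0$ and put
\[
\ell=\si^{-\eps^2},\qquad L=\lceil e^\ell\rceil,\qquad N=L^2 .
\]
We write $A\prec B$, or $A=\Op(B)$, if $|A|\le\si^{-C\eps}B$ for an absolute constant $C$ and all small $\si$. This notation is used finitely many times, and we take $\eps$ so small that always $C\eps<1/100$.

A quantity is \emph{negligible} if it is $O(L^{-n})$ for every $n$. We drop negligible terms without comment. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. All our processes are bounded by a power of $L$. Bounds that hold w.o.p.\ can therefore be used inside expectations and, after stopping, inside stochastic integrals.

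We work on the torus $(\Z/L\Z)^2$, where $x-y$ denotes the shortest representative. For a matrix $W$, we write $W_x$ for its row $x$, $\|W\|$ for its operator norm, $\bar W$ for its entrywise conjugate, and $\tr W=N^{-1}\Tr W$. The entrywise product is $\circ$, and $D_f$ is the diagonal matrix with diagonal $f$. (The bars in $\bP$ and $\bL$ below only mark deterministic reference operators.) We identify a convolution operator with its symbol.

\subsection*{Characteristics}

Let $B_x(t)$ be independent standard Brownian motions and $H_t=\Delta+D_{B(t)}$ for $0\le t\le\si^2$. Let $m=(\Delta-E-i0)^{-1}_{00}$, computed on $\Z^2$, and $b=\im m>0$. Given $\eta_*\in[L^{-1/2},2\si^2]$, define
\[
z_t=E+i\eta_*+(\si^2-t)m,\qquad G=(H_t-z_t)^{-1},\qquad M=G|_{t=0},
\]
\[
\eta=\eta_t=\im z_t,\qquad s=\log(\eta_0/\eta),\qquad \la=\frac1{\si\sqrt\eta}.
\]
Then $\eta_0\asymp\si^2$, $ds=b\,dt/\eta$ and $0\le s\le\ell$. A prime on a function of time denotes $d/ds$. The quantity $\la\propto e^{s/2}$ is the diffusion length. A statement holds \emph{eventually} if it holds at all times with $\eta_t\le\si^{C}$, for some constant $C=C(E)$.

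The matrix $G$ is symmetric. With $\xi_x=G_{xx}-m$, It\^o's formula and the resolvent identity give
\begin{equation}\label{dG}
dG=-GD_{dB}G+GD_\xi G\,dt,\qquad Q:=\im G=\eta\,G\bG .
\end{equation}
In particular $\|G_x\|_2^2=\im G_{xx}/\eta$.

We say that a scalar or matrix martingale $\int\sum_wC^wdB_w$ has \emph{noise $\Gamma$} if
\[
\Big\|\sum_wC^wC^{w*}\Big\|+\Big\|\sum_wC^{w*}C^w\Big\|\lesssim\Gamma^2/\eta .
\]
Here $\Gamma=\Gamma_s$ is deterministic and nondecreasing, with $\Gamma_{s+1}\lesssim\Gamma_s$. By Lemma \ref{l:mart}, w.o.p.\ such a martingale has norm $O(\ell^2\Gamma_s)$ at all times.

\subsection*{The two-point kernel}

Define
\[
P=\frac\eta b\,G\circ\bG,\qquad U=\frac\eta b\,G\circ G,\qquad (\cL f)_x=\sum_yP_{xy}(f_x-f_y).
\]
Let $\chi(q)$ be the symbol of the probability kernel $|M_{xy}|^2/\|M_x\|_2^2$. The deterministic approximation of $P$ is
\[
\bP=\frac{e^{-s}\chi}{1-(1-e^{-s})\chi},\qquad \bP'=\bP^2-\bP,\qquad \bL=1-\bP .
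\]
Its properties are listed in Lemma \ref{l:ref}. On functions with zero sum, set $X=\bL^{-1/2}\cL\bL^{-1/2}-1$.

\begin{prop}\label{p:kernel}
There is $\gamma=\gamma(E)>0$ such that w.o.p., at all times and for all $x,y$,
\[
|G_{xy}-M_{xy}|+|\xi_x|\prec\si,\qquad \|G_x\|_4^4\prec\si^2/\eta,
\]
\[
\|X\|+\|P-\bP\|\prec\si^{2/3},\qquad \|U\|\prec\si^{2/3}+e^{-\gamma s}.
\]
\end{prop}

\subsection*{Words}

The velocity $J_{xy}=i(x-y)_1\Delta_{xy}$ is Hermitian and antisymmetric. Put
\[
K=GJG,\qquad Y=\bG JG,\qquad Z=GJQJG,\qquad a_x=Y_{xx},\qquad F_x=Z_{xx}.
\]
Then $K$ is antisymmetric, $Y$ is Hermitian, $Z$ is symmetric, and $GJ\bG=-\bY$. Also
\begin{equation}\label{alg}
K_{xy}=-i(x-y)_1G_{xy},\qquad Y=(1-2i\eta\bG)K,\qquad Z=\eta KY,
\end{equation}
\begin{equation}\label{adrift}
a_x=2i\eta(K\bG)_{xx}=2b\sum_yP_{xy}(x-y)_1 .
\end{equation}
The matrix $1-2i\eta\bG$ is unitary. The first identity in \eqref{alg} holds up to a negligible error; see \eqref{twist}.

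Since $K_{xx}=0$, equation \eqref{dG} gives
\begin{align}
dK&=-GD_{dB}K-KD_{dB}G+(GD_\xi K+KD_\xi G)\,dt,\notag\\
dY&=-\bG D_{dB}Y-YD_{dB}G+(\bG D_{\bar\xi}Y+YD_\xi G+\bG D_aG)\,dt,\label{dY}\\
dZ&=-GD_{dB}Z-ZD_{dB}G-\tfrac1{2i}(KD_{dB}K+\bY D_{dB}Y)\notag\\
&\quad+\big(GD_FG+GD_\xi Z+ZD_\xi G\big)dt\notag\\
&\quad+\tfrac1{2i}\big(KD_\xi K+\bY D_{\bar\xi}Y+GD_aY+\bY D_aG\big)dt.\label{dZ}
\end{align}

We call $G,K,Y,Z$ and their conjugates \emph{words}. The \emph{degree} of a word is its number of factors $J$. We normalize by $\hW=\la^{-\deg W}W$, and likewise $\hat a=a/\la$ and $\hat F=F/\la^2$. The \emph{left sign} of a word is $+$ or $-$ according as its first factor is $G$ or $\bG$. The \emph{right sign} is defined by the last factor.

The equations above have the common form
\begin{equation}\label{dW}
d\hW=-\sum c\,\hW_1D_{dB}\hW_2-\tfrac12(\deg W)\hW\,ds+\cE_W\,ds .
\end{equation}
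The sum runs over at most four \emph{splittings} $(W_1,W_2)$ of $W$. In each of them the degrees add up to $\deg W$, the word $W_1$ has the left sign of $W$, and $W_2$ has its right sign. Exactly one splitting has $\deg W_2=0$, and for it $W_1=W$ and $c=1$. The term $\cE_W$ is a bounded combination of matrices $\eta\hW_1D_\zeta\hW_2$, where $W_1,W_2$ are words and $\zeta$ is $\xi$, $\hat a$, $\hat F$ or a conjugate.

\begin{prop}\label{p:range}
W.o.p., at all times, $G_{xy}$ is negligible for $|x-y|\ge r:=\si^{-2\eps}\la$, and every word satisfies
\begin{equation}\label{size}
\|\hW\|\prec1/\eta,\qquad \|\hW_x\|_2\prec\eta^{-1/2},\qquad |\hW_{xy}|\prec1 .
\end{equation}
\end{prop}

The transpose of a word is a word up to sign, so columns obey the same bound as rows. It follows that
\begin{equation}\label{err}
\big|(\eta\hW_1D_\zeta\hW_2)_{xy}\big|\prec\|\zeta\|_\infty,\qquad
\big\|(\eta\hW_1D_\zeta\hW_2)_x\big\|_2\prec\|\zeta\|_\infty\,\eta^{-1/2}.
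\end{equation}

The \emph{pair kernel} of two words is $W\odot V=\eta\,\hW\circ\widehat V$. For example, $G\odot\bG=bP$ and $G\odot G=bU$. Schur's test gives $\|W\odot V\|\prec1$. We call $W\odot V$ \emph{charged} if $W$ and $V$ have the same left sign or the same right sign. If the total degree is $j$, then \eqref{dW} gives
\begin{multline}\label{dpair}
d(W\odot V)=\Big(-(1+\tfrac j2)\,W\odot V+b^{-1}\sum c\tilde c\,(W_1\odot V_1)(W_2\odot V_2)+\cE\Big)ds\\+d\cM,
\end{multline}
where $\cM$ is a martingale and the sum runs over splittings of both words. By \eqref{err} and Schur's test, $\|\cE\|\prec\|\xi\|_\infty+\|\hat a\|_\infty+\|\hat F\|_\infty$.

\begin{prop}\label{p:words}
W.o.p., the following hold eventually.

\noindent{\rm(1)} If $\deg W\ge1$ then $|\hW_{xy}|\prec\si^{2/3}$ for all $x,y$. In particular $\|\hat a\|_\infty+\|\hat F\|_\infty\prec\si^{2/3}$.

\noindent{\rm(2)} Every charged pair kernel has operator norm $\Op(\si^{2/3})$.
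\end{prop}

By Proposition \ref{p:kernel} and Lemma \ref{l:free}, $|G_{xy}|\prec\si$ except for $O(\si^{-4})$ values of $y$. Once $\eta$ is small, these exceptions do not matter. More precisely, eventually we have
\begin{equation}\label{flat}
\|\zeta\|_\infty\prec\Gamma,\ \ \|\zeta\|_2\prec\frac{\Gamma}{\sqrt\eta}\quad\Longrightarrow\quad
\|\hW_x\circ\zeta\|_2\prec\frac{\Gamma}{\sqrt\eta}\cdot
\begin{cases}\si,&\deg W=0,\\ \si^{2/3},&\deg W\ge1.\end{cases}
\end{equation}
The second case is part (1) of Proposition \ref{p:words}.

\section{Analysis of the one-loop terms}\label{s:loop}

In this section we assume Propositions \ref{p:kernel}--\ref{p:words} and take $\eta_*=L^{-1/2}$. By translation invariance, an expectation at the site $0$ equals the expected average over all sites. The analogue of $g/2$ along the flow is
\[
\kappa=\E\tr(QJQJ)=\eta^2\,\E\|K_0\|_2^2=\eta^2\,\E\sum_xx_1^2|G_{0x}|^2 .
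\]
Its initial value is $\kappa_0=\frac12g_0(1+O(\si^2))$ by Lemma \ref{l:free}. Test the bound on $X$ with the plane wave of momentum $(2\pi/L,0)$, and use \eqref{smallq}. This gives
\begin{equation}\label{drude}
\kappa=\kappa_0\,(1+\Op(\si^{2/3})).
\end{equation}

The coefficient of $dB_w$ in $dQ$ is $Q^w=-\im(uu^{\mathsf T})$, where $u$ is column $w$ of $G$. We have $u^{\mathsf T}Ju=0$ and $\bar u^{\mathsf T}Ju=-u^{\mathsf T}J\bar u=a_w$. Therefore $\Tr(Q^wJQ^wJ)=-a_w^2/2$. The drift of $Q$ is $\im(GD_\xi G)$, and $JQJ$ is real. Hence we have the exact identity
\begin{equation}\label{dkappa}
\kappa'=\frac1{b\si^2}\Big(-\frac12\E\hat a_0^2+2\im\E\,\xi_0\hat F_0\Big).
\end{equation}

Before the proof we describe the mechanism. By \eqref{adrift}, $a_x$ is the local drift of the random walk with kernel $P$, and \eqref{dkappa} says that its fluctuations cost conductivity. These fluctuations are driven by $\sum_y|Y_{xy}|^2|G_{xy}|^2$. The derivative of this sum is essentially the probability that a loop of four $\bP$-steps closes. In the plane this probability is of order $\la^{-2}$, which compensates exactly for the size of $Y$. So the loss per unit of $s$ is a pure number.

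\subsection*{Locality}

For a random field $\zeta$ write $\tilde\zeta(q)=N^{-1/2}\sum_x\zeta_xe^{iq\cdot x}$.

\begin{lem}\label{l:local}
Let $\zeta$ be a translation covariant field formed from boundedly many words, copies of $\bP$, and bounded convolution kernels, by matrix and entrywise products. Suppose that the convolution kernels occur only as entrywise factors of words. Then for $q\ne0$ we have $\E|\tilde\zeta(q)|^2\prec\la^2\,\E|\zeta_0|^2$, up to a negligible term.
\end{lem}

\begin{proof}
All factors have range $O(r)$, by Proposition \ref{p:range} and Lemma \ref{l:ref}. Resample the potential outside the ball of radius $Cr$ about $x$. Proposition \ref{p:range} applies to both potentials, so by the resolvent identity $\zeta_x$ changes negligibly w.o.p. Thus $\zeta_x$ is negligibly close in $L^2$ to a function of the potential in the ball. The covariance of $\zeta_x$ and $\zeta_y$ is then negligible for $|x-y|>2Cr$, and the claim follows.
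\end{proof}

\subsection*{Sums of four words}

For four words of total degree $j\le2$, define
\[
\cI(W^1,W^2,W^3,W^4)=\eta\,\E\sum_y\prod_{i=1}^4\hW^i_{0y}.
\]
We call the quadruple \emph{neutral} if exactly two of the left signs and exactly two of the right signs are $+$.

\begin{lem}\label{l:four}
Eventually, $\cI\prec\si^{7/3}$ for every quadruple that is not neutral, and
\[
\cI(G,G,\bG,\bG)=\frac{b^3}{\pi\kappa_0}+\Op(\si^{7/3}),\qquad
\cI(G,\bG,Y,\bY)=\frac{b^2\si^2}{4\pi}+\Op(\si^{7/3}).
\]
\end{lem}

\begin{proof}
Apply \eqref{dW} to the product. Consider a term in which one word is replaced by its $\cE_W$. One of the other three words has degree zero. Group it with a second word, and group the third word with $\cE_W$. By Cauchy--Schwarz, \eqref{err} and \eqref{flat}, the term is $\Op(\si\cdot\si^{2/3}\cdot\si^{2/3})$. Hence, eventually,
\begin{equation}\label{dI}
\cI'=-(1+\tfrac j2)\,\cI+\frac1{b\eta}\sum c\tilde c\;\E\tr(A_1^{\mathsf T}A_2A_3)+\Op(\si^{7/3}).
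\end{equation}
The sum runs over the choices of two of the four words, say $W$ and $V$, and of a splitting of each. Here $A_1$ is the pair kernel of the two other words, $A_2=W_1\odot V_1$ and $A_3=W_2\odot V_2$.

By \eqref{flat}, a pair kernel $A$ satisfies $\tr AA^*\prec\si^2\eta$ if it contains a word of degree zero, and $\tr AA^*\prec\si^{4/3}\eta$ in any case. Since $j\le2$, at most one of $A_1,A_2,A_3$ contains no word of degree zero. Suppose that one of the three is charged. Bound it in operator norm and the other two in Hilbert--Schmidt norm. This shows that the term contributes $\Op(\si^{2/3}\cdot\si\cdot\si^{2/3})$ to \eqref{dI}. The same estimate, together with \eqref{trP}, lets us replace any factor $P$ by $\bP$.

The four left signs are shared between $A_1$ and $A_2$, and the four right signs between $A_1$ and $A_3$. So if the quadruple is not neutral, every term has a charged factor, and $\cI'=-(1+j/2)\cI+\Op(\si^{7/3})$. We have $\cI\prec1$ at all times, so the initial value is forgotten after a time of order $\log(1/\si)$. This proves the first claim.

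For $(G,G,\bG,\bG)$ there are four terms without a charged factor, and in each $A_1=A_2=A_3=bP$. By \eqref{trP},
\[
\cI'=-\cI+\frac{4b^2}\eta\tr\bP^3+\Op(\si^{7/3})=-\cI+\frac{b^3}{\pi\kappa_0}+\Op(\si^{7/3}),
\]
which gives the second claim.

Finally consider $(G,\bG,Y,\bY)$, and let $\cA=Y\odot\bY$. The signs of $Y$ are $(-,+)$, so a pair kernel of one of $G,\bG$ with one of $Y,\bY$ is always charged. Three terms remain. One comes from splitting $G$ and $\bG$, and two from splitting $Y$ and $\bY$. Therefore
\begin{equation}\label{dI2}
\cI'=-2\cI+\frac{3b}{\eta}\tr\big(\E\cA\,\bP^2\big)+\Op(\si^{7/3}).
\end{equation}

Let $\alpha(q)$ be the symbol of the convolution operator $\E\cA$. By \eqref{dpair}, the drift of $\cA$ is $-2\cA+P\cA+\cA P$ up to a matrix of norm $\Op(\si^{2/3})$. Thus
\[
\alpha'=2(\bP-1)\alpha+\Op(\si^{2/3}).
\]
The function $\bP^2$ solves this equation without the error term.

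Let $|q|\le1/(\si\la)$, and start the equation at time $s-6\log(1/\si)$. At that time $|q|\la\le\si^2$, so $\bP(q)=1+O(\si^4)$. Also $\alpha(q)=\alpha(0)+\Op(\si^2)$, because $\cA$ has range $O(r)$. Moreover $\alpha(0)=\si^2\kappa$. Using \eqref{drude} we obtain, at time $s$,
\[
\alpha(q)=\si^2\kappa_0\,\bP(q)^2+\Op(\si^{2/3}).
\]
For all other $q$ we use $\alpha\prec1$. By \eqref{largeq}, their contribution to the trace in \eqref{dI2} is $\Op(e^{-2s}+\si^2\la^{-2})$, which is eventually $\Op(\si^4\eta)$. Now \eqref{trP} gives
\[
\frac{3b}\eta\tr(\E\cA\,\bP^2)=\frac{3b\si^2\kappa_0}\eta\tr\bP^4+\Op(\si^{8/3})=\frac{b^2\si^2}{2\pi}+\Op(\si^{8/3}).
\]
Inserting this into \eqref{dI2} proves the last claim.
\end{proof}

\subsection*{The two terms in the derivative of the conductivity}

\begin{lem}\label{l:two}
Eventually,
\[
\E\,\xi_0\hat F_0\prec\si^{7/3},\qquad \E\hat a_0^2=\frac{b\si^2}{2\pi}+\Op(\si^{7/3}).
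\]
\end{lem}

\begin{proof}
We start with the first bound. The diagonal of \eqref{dG} reads
\begin{equation}\label{dxi}
d\xi_x=(U\xi)_x\,ds-\sum_wG_{xw}^2\,dB_w .
\end{equation}
By \eqref{dZ}, the drift of $\hat F$ per unit of $s$ is $-\hat F$ plus a bounded combination of
\[
U\hat F,\quad (G\odot Z)\xi,\quad (K\odot K)\xi,\quad (\bY\odot\bY)\bar\xi,\quad (G\odot\bY)\hat a .
\]
All five kernels are charged. The average over sites of $\xi$ times any of these vectors is therefore $\Op(\si\cdot\si^{2/3}\cdot\si^{2/3})$. The same bound holds for the average of $\hat F\circ U\xi$.

The expected covariation of $\xi_0$ and $\hat F_0$, per unit of $s$, is a bounded combination of $\cI(G,G,G,Z)$, $\cI(G,G,K,K)$ and $\cI(G,G,\bY,\bY)$. In each of these all left signs are $+$, so Lemma \ref{l:four} applies. Thus $(\E\xi_0\hat F_0)'=-\E\xi_0\hat F_0+\Op(\si^{7/3})$, and the first bound follows.

The diagonal of \eqref{dY} reads
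\begin{equation}\label{da}
da_x=\Big(Pa+\frac{2\la}b\re\big((Y\odot G)\xi\big)\Big)_xds-2\sum_w\re(Y_{xw}G_{xw})\,dB_w .
\end{equation}
The kernel $Y\odot G$ is charged, and $(Y,Y,G,G)$ is not neutral. Hence
\begin{multline}\label{da2}
(\E\hat a_0^2)'=-\big(1+\Op(\si^{2/3})\big)\E\hat a_0^2+\frac2N\E\ip{\hat a,\bP\hat a}\\+\frac2b\,\cI(G,\bG,Y,\bY)+\Op(\si^{7/3}).
\end{multline}

To bound the term with $\bP$, we claim that eventually
\begin{equation}\label{low}
\E|\tilde a(q)|^2\prec\si^{8/3}\la^4\qquad\text{for }|q|\le\si^{-1/6}/\la .
\end{equation}
Since $\sum_xa_x=0$ by \eqref{adrift}, we may assume $q\ne0$. By \eqref{da},
\[
d\tilde a(q)=\bP(q)\tilde a(q)\,ds+\tilde\zeta(q)\,ds+d\cM,\qquad \zeta=(P-\bP)a+\frac{2\la}b\re\big((Y\odot G)\xi\big).
\]
The operator norm bounds give $\E\zeta_0^2\prec\si^{8/3}\la^2$. By Lemma \ref{l:local}, $\E|\tilde\zeta(q)|^2\prec\si^{8/3}\la^4$. The quadratic variation of $\cM$ per unit of $s$ is at most $C\eta\|Y\circ G\|^2\prec\si^{10/3}\la^4$. Now $|\bP(q)|\le1$ and $\la^2\propto e^s$. So over any time interval, the $L^2$ norm of $\tilde a(q)/\la^2$ increases by at most $\Op(\si^{4/3})$.

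For the starting value, use \eqref{adrift} and the symmetry of $P$ to write
\[
\tilde a(q)=N^{-1/2}\sum_xe^{iq\cdot x}\;b\sum_yP_{xy}(x-y)_1\big(1-e^{iq\cdot(y-x)}\big).
\]
The inner sum is $\Op(|q|\la^2)$. By Lemma \ref{l:local}, the $L^2$ norm of $\tilde a(q)/\la^2$ is therefore $\Op(|q|\la)$ at every time. At time $s-5\log(1/\si)$ this is $\Op(\si^2)$. This proves \eqref{low}.

There are $O(N\si^{-1/3}\la^{-2})$ momenta in \eqref{low}. For all others, $|\bP(q)|\lesssim\si^{1/3}$ eventually, by \eqref{largeq}. Thus
\[
N^{-1}\big|\E\ip{\hat a,\bP\hat a}\big|\prec\si^{7/3}+\si^{1/3}\E\hat a_0^2 .
\]
With Lemma \ref{l:four}, equation \eqref{da2} becomes
\[
(\E\hat a_0^2)'=-\big(1+\Op(\si^{1/3})\big)\E\hat a_0^2+\frac{b\si^2}{2\pi}+\Op(\si^{7/3}),
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:mf} and of Corollary \ref{c:beta}]
By \eqref{dkappa} and Lemma \ref{l:two}, eventually
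\begin{equation}\label{rg}
\kappa'=-\frac1{4\pi}+\Op(\si^{1/3}).
\end{equation}

Next let $\varrho=\im G_{00}$. Then $\varrho=b+\Op(\si)$ w.o.p., and Jensen's inequality gives $\varrho\ge\eta/(4+|B_0(t)-z_t|^2)$. So the exceptional event is harmless for every real $k$. By \eqref{dxi} and Lemma \ref{l:four}, the expected quadratic variation of $\varrho$ per unit of $s$ is
\[
\frac{\cI(G,G,\bG,\bG)-\re\cI(G,G,G,G)}{2b}=\frac{b^2}{2\pi\kappa_0}+\Op(\si^{7/3}).
\]
The drift of $\varrho$ contributes
\[
k\,\E\Big[\Big(\frac{\varrho^{k-1}}{\E\varrho^k}-\frac1{\E\varrho}\Big)\im(U\xi)_0\Big]\prec\si\cdot\si^{5/3}
\]
to the derivative of $\log(\E\varrho^k/(\E\varrho)^k)$. Therefore
\begin{equation}\label{rg2}
\Big(\log\frac{\E\varrho^k}{(\E\varrho)^k}\Big)'=\frac{k(k-1)}{4\pi\kappa_0}+\Op(\si^{7/3}).
\end{equation}
Integrating \eqref{rg} and \eqref{rg2} in $s$ multiplies the errors by at most $\ell\prec1$.

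It remains to pass from the characteristic to fixed $\si$ and $E$. Take $c<\eps^2$. Given $\eta$ in \eqref{window}, choose $t$ with $\eta_t=\eta$. The potential of $H_t-\re z_t$ is Gaussian, and its mean and variance differ from those for $H-E$ by $O(\eta)$. On the ball of radius $Cr$ about $0$, the two laws are at total variation distance $O(r\eta/\si^2)$. This is at most $\si^6$ if $C_0$ is large. Couple the two potentials optimally on this ball.

Propositions \ref{p:kernel} and \ref{p:range} apply to both operators on the torus, since the second is the endpoint of the characteristic with $\eta_*=\eta$. When the potentials agree on the ball, row $0$ of the two resolvents differs negligibly. Otherwise we use that $\eta^2\|K_0\|_2^2\prec\si^{-2}$ and $\varrho\asymp1$ w.o.p. Finally, the torus can be replaced by $\Z^2$ at negligible cost by \eqref{CT}. Using the symmetry between the two coordinates, we get $g(\eta)=2\kappa+\Op(\si^4)$. The moments of $\varrho$ agree up to $O(\si^6)$.

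Theorem \ref{t:main} now follows from \eqref{drude} and \eqref{rg}. Since $R(\eta)^2=g(\eta)/(\eta\,\E\varrho(\eta))$, we have
\[
\log\frac{R(\eta')}{R(\eta)}=\frac12\log\frac\eta{\eta'}+O(\si^{1/2}).
\]
This gives Corollary \ref{c:beta} and, with \eqref{rg2}, Theorem \ref{t:mf}.
\end{proof}

\section{Convergence of the two-point kernel}\label{s:kernel}

This section proves Proposition \ref{p:kernel}. Let $\delta=\si^{1-\eps}$ and $\theta=\si^{2-\eps}$, and take $\gamma$ from Lemma \ref{l:free}. We stop the flow when one of the inequalities
\begin{equation}\label{boot}
\begin{gathered}
\max_{x,y}|G_{xy}-M_{xy}|\le\delta,\qquad \eta\max_x\|G_x\|_4^4\le\theta,\\
\|U\|\le1-\gamma,\qquad \|X\|\le\si^{1/2}
\end{gathered}
\end{equation}
becomes an equality. By Lemma \ref{l:free}, all four are strict at time $0$. We will show that w.o.p.\ each stays strict up to and including the stopping time. By continuity the flow is then never stopped, and the estimates below prove the proposition.

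Up to the stopping time we have $\|\xi\|_\infty\lesssim\delta$, the row sums of $P$ are $1+O(\delta)$, and
\begin{equation}\label{GDG}
\|(GD_\xi G)_x\|_\infty\lesssim\delta/\eta,\qquad \|(GD_\xi G)_x\|_2\lesssim\delta\eta^{-3/2}.
\end{equation}

\begin{step}
For every vector $\zeta$ and every $x$,
\begin{equation}\label{star}
\sum_w|G_{xw}|^2|(G\zeta)_w|^2\prec\si^{4/3}\eta^{-2}\|\zeta\|_2^2 .
\end{equation}
\end{step}

By \eqref{boot} and Lemma \ref{l:free}, $|G_{xw}|^2\prec(1+|x-w|)^{-1}+\si^2$. So the sites with $|x-w|\ge\si^{-4/3}$ contribute $\Op(\si^{4/3})\|G\zeta\|_2^2$.

Let $\Pi$ be the restriction to a ball of radius $n\le2\si^{-4/3}$. The entrywise bound shows that $\Pi Q\Pi$ has Hilbert--Schmidt norm $\Op(n^{3/2})$. Hence $\|\Pi G\|^2=\|\Pi Q\Pi\|/\eta\prec n^{3/2}/\eta$. Summing over dyadic shells, the remaining sites contribute $\Op(\si^{-2/3}\eta^{-1})\|\zeta\|_2^2$. Since $\eta\lesssim\si^2$, we get \eqref{star}.

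\begin{step}
The bound on $U$.
\end{step}

By \eqref{dG},
\begin{equation}\label{dU}
dU=(U^2-U+\cE)\,ds+\sum_wU^wdB_w,\qquad U^w_{xy}=-\frac{2\eta}bG_{xw}G_{wy}G_{xy}.
\end{equation}
Here $\cE$ is symmetric, and $\|\cE\|_{\infty\to\infty}\lesssim\delta$ by \eqref{GDG}. Taking $\zeta=f\circ G_x$ in \eqref{star} gives
\begin{equation}\label{Uw}
\sum_w|(U^wf)_x|^2\prec\si^{4/3}\|f\circ G_x\|_2^2 .
\end{equation}
Sum over $x$ and use that $U^w$ is symmetric. This shows that the martingale in \eqref{dU} has noise $\Op(\si^{2/3})$. Subtracting it from $U$ and applying Duhamel's formula, we get
\[
\|U_s\|\le e^{-s}(1-2\gamma)+(1-\gamma)\int_0^se^{u-s}\|U_u\|\,du+\Op(\si^{2/3}).
\]
Gronwall's lemma gives $\|U_s\|\le(1-2\gamma)e^{-\gamma s}+\Op(\si^{2/3})$, as required.

\begin{step}
The local law.
\end{step}

In $\ell^\infty$, equation \eqref{dxi} could grow like $e^s$. The next lemma rules this out. It will be used again in Section \ref{s:range}.

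\begin{lem}\label{l:stab}
Let $f$ be a vector-valued process on $s\ge s_0$ with
\[
df=(Uf+f^0)\,ds+\sum_wf^wdB_w .
\]
Suppose that $\|f(s_0)\|_\infty\lesssim\Gamma_{s_0}$, that $\|f^0\|_\infty\lesssim\Gamma$, and that the martingale part of each coordinate has noise $\Gamma$. Then w.o.p.\ $\|f\|_\infty\lesssim\ell^3\Gamma$ up to the stopping time.
\end{lem}

\begin{proof}
We have $\|U^n\|_{\infty\to\infty}\le\min\big((1+C\delta)^n,\sqrt N(1-\gamma)^n\big)$. So $S=(1-U)^{-1}$ satisfies $\|S\|_{\infty\to\infty}\lesssim\ell$. Put $v=Sf$, and stop also when $\|v\|_\infty=\si^{-1/3}\Gamma$.

Apply It\^o's formula to $f=(1-U)v$ and use \eqref{dU}. The leading drifts cancel, because $Uf+(U^2-U)v=0$. What remains is
\[
dv=\sum_wv^wdB_w+S(f^0+\cE v)\,ds+S\sum_wU^wv^w\,dt,\qquad v^w=S(f^w+U^wv).
\]
By \eqref{Uw} and Minkowski's inequality, $\max_x(\sum_w|v^w_x|^2)^{1/2}\lesssim\ell\,\Gamma\eta^{-1/2}$. Two applications of Cauchy--Schwarz then give
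\[
\Big|\sum_w(U^wv^w)_x\Big|\lesssim\eta\sum_y|G_{xy}|\Big(\sum_w|G_{xw}G_{wy}|^2\Big)^{1/2}\frac{\ell\,\Gamma}{\sqrt\eta}\lesssim\frac{\ell\,\Gamma}\eta .
\]
Hence $\|v\|_\infty\lesssim\ell^3\Gamma$ w.o.p., and the additional stopping does not occur. Finally $\|f\|_\infty\le3\|v\|_\infty$.
\end{proof}

Apply the lemma to \eqref{dxi} with $\Gamma=\theta^{1/2}$. This gives $\|\xi\|_\infty\lesssim\ell^3\theta^{1/2}$. In \eqref{dG}, every entry has noise $\theta^{1/2}$ and drift $O(\|\xi\|_\infty)$ per unit of $s$. Therefore $|G_{xy}-M_{xy}|\lesssim\ell^4\theta^{1/2}$, which is much smaller than $\delta$.

\begin{step}
The bound on $X$.
\end{step}

By \eqref{dG},
\begin{multline}\label{dP}
dP_{xy}=(P^2-P)_{xy}\,ds+\frac{2\eta}b\re\big(\bG_{xy}(GD_\xi G)_{xy}\big)dt\\-\frac{2\eta}b\sum_w\re\big(\bG_{xy}G_{xw}G_{wy}\big)dB_w .
\end{multline}
Fix a real $f$ and let $T=D_fG-GD_f$. Then $\ip{f,\cL f}=\frac12\sum P_{xy}(f_x-f_y)^2=\frac\eta{2b}\|T\|_{\rm HS}^2$. Write $f_x-f_y=(f_x-f_w)-(f_y-f_w)$ to get
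\[
\frac12\sum_{x,y}(P^2)_{xy}(f_x-f_y)^2=(2+O(\delta))\ip{f,\cL f}-\|\cL f\|_2^2 .
\]
The commutator of $D_f$ with $GD_\xi G$ is $TD_\xi G+GD_\xi T$. So the second term of \eqref{dP} contributes $O(\delta)\ip{f,\cL f}\,ds$ to the quadratic form. Hence
\[
d\cL=(\cL-\cL^2+\cE)\,ds+\sum_w\cL^wdB_w,\qquad \pm\cE\le C\delta\cL .
\]
Since $\bL'=\bL-\bL^2$, a direct computation gives
\begin{equation}\label{dX}
dX=\Big(-\tfrac12(\bL X+X\bL)-X\bL X+O(\delta)\Big)ds+\sum_w\bL^{-1/2}\cL^w\bL^{-1/2}dB_w .
\end{equation}

To estimate the noise, let $\zeta^x_y=\bG_{xy}(f_x-f_y)$. Then
\[
(\cL^wf)_x=-\frac{2\eta}b\re\big(G_{xw}(G\zeta^x)_w\big),\qquad \sum_x\|\zeta^x\|_2^2=\frac{2b}\eta\ip{f,\cL f}.
\]
By \eqref{star} and by Cauchy--Schwarz, respectively,
\[
\sum_w\|\cL^wf\|_2^2\prec\frac{\si^{4/3}}\eta\ip{f,\cL f},\qquad \sum_w\|\cL^wf\|_1^2\lesssim\frac1{\eta^2}\ip{f,\cL f}.
\]
Together with \eqref{quad} and $\cL\le2\bL$, this shows that the martingale in \eqref{dX} has noise $\Op(\si^{2/3})$.

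Since $0\le\bL\le2$, the linear part of \eqref{dX} generates contractions, and $\|X\bL X\|\le2\si$. Subtracting the martingale and using Duhamel's formula gives $\|X\|\prec\si^{2/3}$. As $P=1-\cL+O(\delta)$, we also get $\|P-\bP\|\prec\si^{2/3}$.

\begin{step}
The fourth moments.
\end{step}

Let $\iota=\eta\|G_x\|_4^4$ and $f=G_x\circ\bG_x$. The second-order It\^o term in $d\iota$ is at most $6\eta\ip{f,Pf}\,ds$. By Step 4 and \eqref{quad}, this is at most $(\iota/2+C\ell\si^2)\,ds$. It is compensated by the term $-\iota\,ds$ that comes from the factor $\eta$. By H\"older's inequality and \eqref{GDG}, the drift of $G$ contributes $O(\theta^{3/4}\delta)\,ds=o(\si^2)\,ds$.

The coefficient of $dB_w$ is $-4\eta\re\big(G_{xw}(G\zeta)_w\big)$, where $\zeta_y=|G_{xy}|^2\bG_{xy}$. Split $\zeta=\zeta^1+\zeta^2$ according as $|x-y|\le\delta^{-2}$ or not. Then $|\zeta^1_y|\lesssim(1+|x-y|)^{-3/2}$, and $|G_{wy}|\lesssim(1+|w-y|)^{-1/2}+\delta$. It follows that $\|G\zeta^1\|_\infty\lesssim\ell$, so this part has noise $\ell\si^2$. Next, $\|\zeta^2\|_2^2\lesssim\delta^2\theta/\eta$. By \eqref{star}, that part has noise $\Op(\si^{8/3})$.

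Initially $\iota\lesssim\ell\si^2$. Therefore w.o.p.\ $\iota\lesssim\ell^3\si^2$, which is much smaller than $\theta$. This completes the proof of Proposition \ref{p:kernel}. \qed

\section{The range of the resolvent}\label{s:range}

For $\vartheta\in\mathbb C$ let $H^\vartheta_{xy}=e^{i\vartheta(x-y)_1}(H_t)_{xy}$ and $G^\vartheta=(H^\vartheta-z_t)^{-1}$. For real $\vartheta$, write $G^\vartheta$ as a sum over images of the resolvent of the periodic extension of $H_t$ to $\Z^2$. By \eqref{CT} and $\eta L\ge L^{1/2}$, all other images are negligible, and
\begin{equation}\label{twist}
\partial_\vartheta^nG^\vartheta_{xy}\big|_{\vartheta=0}=\big(i(x-y)_1\big)^nG_{xy}\qquad\text{for }n\le2\ell^2
\end{equation}
up to a negligible error. The case $n=1$ is the first identity in \eqref{alg}.

\begin{proof}[Proof of Proposition \ref{p:range}]
Put
\[
\cO=Q^{1/2}JQ^{1/2},\qquad n_x=\frac\eta{\la^2}\|K_x\|_2^2=\frac b{\la^2}\sum_yP_{xy}(x-y)_1^2 .
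\]
Initially $\|\cO\|\lesssim\la$ and $n_x\le C_1$ for a constant $C_1$. We run simultaneously the $O(\ell)$ characteristics with parameters $2^j\eta_*\le2\si^2$, each with its own $\eta$, $s$ and $\la$. We use both coordinate directions for $J$. We stop when, for one of these choices,
\[
\|\cO\|=\si^{-\eps}\la\qquad\text{or}\qquad\max_xn_x=2C_1 .
\]
We first derive the proposition up to the stopping time, and then show that w.o.p.\ this time is not reached.

\medskip\noindent\emph{Decay.}
Let $\Pi_w$ be the spectral projection of $H_t$ onto $\{u:|u-\re z_t|\le w\}$. For $\eta\le w\le\si^2$, one of our characteristics has height comparable to $w$, and on it $Q\gtrsim\Pi_w/w$. Therefore
\[
\|\Pi_wJ\Pi_w\|\lesssim\si^{-\eps}\sqrt w/\si .
\]
For larger $w$ the same bound follows from $\|J\|\le2$. Let $|G|=(G\bG)^{1/2}$. A dyadic decomposition of the spectrum now gives
\[
\big\||G|^{1/2}J|G|^{1/2}\big\|\lesssim\ell\si^{-\eps}\la .
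\]
We have $H^\vartheta=H_t+\vartheta J+O(|\vartheta|^2)$ and $\la^{-2}/\eta=\si^2$. So a Neumann series shows that $\|G^\vartheta\|\le2/\eta$ for $|\vartheta|\le c\,\si^{\eps}/(\ell\la)$. Apply Cauchy's estimate to \eqref{twist} with $n=\lceil\ell^2\rceil$. We find that $G_{xy}$ is negligible once $|(x-y)_1|\ge C\ell^3\si^{-\eps}\la$. The same holds in the other direction, so $G$ has range $r$.

We have $\|K\|=\|Y\|=\|\cO\|/\eta$ and $|K_{xy}|\le r|G_{xy}|$. The bounds \eqref{size} follow from these and \eqref{alg}.

\medskip\noindent\emph{The local drift.}
Fix $x$. Let $f$ have Lipschitz constant $O(1)$, vanish for $|y-x|\ge3r$, and equal $(y-x)_1$ for $|y-x|\le2r$. For $|y-x|\le r$ we have $a_y=2b(\cL f)_y$ by \eqref{adrift}. For such $y$ the value $(\bL f)_y$ is negligible, since $\bP$ is symmetric and has range $r$. Moreover $\|P_x\|_2^2\prec\si^2\eta=\la^{-2}$, and $\ip{f,\bL f}\lesssim\la^2r^2$ by \eqref{largeq}. Consequently
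\[
|(Pa)_x|=2b\big|\ip{P_x,(\cL-\bL)f}\big|\lesssim\|X\|\,\|P_x\|_2\,\la r\prec\si^{2/3}\la .
\]

Next, write $Y=K-2i\eta\bG K$. Use the fourth moment bound for the first term and \eqref{star} for the second. This gives
\[
\sum_w|G_{xw}|^2|Y_{wy}|^2\prec\si^{4/3}\la^2/\eta .
\]
So every entry of $Y$ has noise $\Op(\si^{2/3}\la)$. Since $a=0$ at time $0$, equations \eqref{da} and \eqref{err} give $\|a\|_\infty\prec\si^{2/3}\la$. Returning to \eqref{dY}, we obtain
\begin{equation}\label{Yentry}
\|\hat a\|_\infty\prec\si^{2/3},\qquad |\widehat Y_{xy}|\prec\si^{2/3}+e^{-s/2}.
\end{equation}

\medskip\noindent\emph{The bound on $n_x$.}
Use \eqref{dP}, and expand $(x-y)_1^2$ about the intermediate site of $P^2$. The two squares contribute $(Pn)_x$ and $(1+O(\delta))n_x$. The cross term is $\Op(\|\hat a\|_\infty)$ by \eqref{adrift}. The term with $\xi$ is $\Op(\si)$ by \eqref{GDG} and the bound on the range. By \eqref{star} with $\zeta_y=(x-y)_1^2\bG_{xy}$, the noise is $\Op(\si^{2/3})$. Hence
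\[
dn=\big(Pn-n+\Op(\si^{2/3})\big)ds+d\cM .
\]
The entries of $P$ are nonnegative and its row sums are $1+O(\delta)$. The maximum principle, applied to $n-\cM$, gives $n_x\le C_1+\Op(\si^{2/3})$.

\medskip\noindent\emph{The bound on $\cO$.}
Let $p=\lceil\ell^2\rceil$ and $\Sigma=\Tr\cO^{2p}=\Tr(QJ)^{2p}$. The drift of $Q$ has the form $Q^{1/2}TQ^{1/2}$ with $\|T\|\lesssim\delta/\eta$. It contributes $O(p\delta\Sigma)\,ds$ to $d\Sigma$.

Let $u$ be column $w$ of $G$. The second-order term is a sum over $w$ of $O(p^2)$ products
\begin{equation}\label{prod}
\big(u_1^{\mathsf T}J(QJ)^iu_2\big)\big(u_2^{\mathsf T}J(QJ)^ju_1\big),\qquad i+j=2p-2,\quad u_1,u_2\in\{u,\bar u\}.
\end{equation}
Write $u=\eta^{-1/2}Q^{1/2}\phi$, where $\phi$ is column $w$ of the unitary matrix $G|G|^{-1}$. Put
\[
\mu_j=\ip{\phi,|\cO|^j\phi}+\ip{\bar\phi,|\cO|^j\bar\phi}.
\]
The sequence $\mu_j$ is log-convex, $\sum_w\mu_j=2\Tr|\cO|^j$, and $\mu_2=2\eta\la^2n_w$.

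If $i,j\ge1$, then \eqref{prod} is at most $\eta^{-2}\mu_{i+1}\mu_{j+1}\le\eta^{-2}\mu_2\mu_{2p-2}$ in modulus. If $i=0$ or $j=0$, it is at most $|a_w|\eta^{-1}\mu_{2p-1}$, and $|a_w|\le\la$. So the drift of $\Sigma$ per unit of $s$ is at most
\[
Cp\delta\Sigma+Cp^2\big(\la^2\Tr\cO^{2p-2}+\la\Tr|\cO|^{2p-1}\big)\le p\Sigma+Np\,(Cp\la)^{2p}.
\]
Since $\la^{2p}\propto e^{ps}$, the drift of $\Sigma/\la^{2p}$ is at most $Np(Cp)^{2p}$. The maximal inequality for nonnegative supermartingales now gives $\|\cO\|\lesssim\ell^2\la$ at all times, w.o.p. This is much smaller than $\si^{-\eps}\la$, so the flow is not stopped.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:words}]
For $K$, part (1) follows from \eqref{alg}, the bound on the range, and the entrywise bound on $G$. For $Y$ it follows from \eqref{Yentry}. So \eqref{flat} holds for words of degree at most one from some time $s_0=O(\log(1/\si))$ on.

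Every splitting of $Z$ contains a word of degree at most one. Hence, after $s_0$, each entry of $Z$ has noise $\Op(\si^{2/3}\la^2)$. By \eqref{dZ}, \eqref{err} and \eqref{Yentry}, the drift of $F$ per unit of $s$ is $UF+\Op(\si^{2/3}\la^2)$. Lemma \ref{l:stab} gives
\[
\|F\|_\infty\prec\si^{2/3}\la^2+\la_{s_0}^2 ,
\]
which is eventually $\Op(\si^{2/3}\la^2)$. From then on every entry of $Z$ also has drift $\Op(\si^{2/3}\la^2)$. This proves part (1).

For part (2) we may assume, by transposition, that the left signs agree. We use induction on the total degree $j$. For $j=0$ the kernel is $bU$ or $b\bar U$, and Proposition \ref{p:kernel} applies.

Let $j\ge1$ and consider \eqref{dpair}. Each factor $W_1\odot V_1$ again has equal left signs. It has degree less than $j$, except in one term. In that term $W_1\odot V_1=W\odot V$, and $b^{-1}W_2\odot V_2$ is one of $P,U,\bar U$, so has norm at most $1+\Op(\si)$. By induction, all the other products are eventually $\Op(\si^{2/3})$ in norm. By part (1), so is $\cE$.

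The coefficient of $dB_w$ in \eqref{dpair}, applied to a vector $f$, has entry $x$ equal to a bounded combination of terms
\[
\eta\,(\hW_1)_{xw}\,\zeta_w,\qquad \zeta=\hW_2(f\circ\widehat V_x),
\]
and of the same terms with $W$ and $V$ exchanged. By \eqref{size}, the vector $\zeta$ satisfies the hypothesis of \eqref{flat} with $\Gamma=\eta^{-1/2}\|f\circ\widehat V_x\|_2$. So the sum of squares over $w$ is $\Op(\si^{4/3})\|f\circ\widehat V_x\|_2^2$. Summing over $x$ gives $\Op(\si^{4/3}/\eta)\|f\|_2^2$. The adjoint has the same form, so the noise is $\Op(\si^{2/3})$.

After subtracting the martingale, the norm of $W\odot V$ decays at rate at least $j/2-\Op(\si)$, with a source of size $\Op(\si^{2/3})$. Its starting value is $\Op(1)$. Part (2) follows.
\end{proof}

\section{Appendix}\label{s:app}

We use the Combes--Thomas bound \cite{CT}: for every real potential $V$ on $\Z^2$ and $0<\im z\le1$,
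\begin{equation}\label{CT}
\big|(\Delta+V-z)^{-1}_{xy}\big|\le\frac2{\im z}\,e^{-c\,|x-y|\im z}.
\end{equation}
In particular, $M$ differs negligibly from the free resolvent on $\Z^2$, and we compute with the latter.

\subsection*{The free resolvent}

\begin{lem}\label{l:free}
For small $\si$ we have $M_{00}=m+O(\si^2)$, $|M_{0x}|\lesssim(1+|x|)^{-1/2}$ and $\|M_0\|_4^4\lesssim\ell$. For some $\gamma>0$ and all $q\in[-\pi,\pi]^2$,
\[
1-\chi(q)\gtrsim\min(1,|q|^2/\eta_0^2),\qquad \frac{\eta_0}b\|M\circ M\|\le1-2\gamma .
\]
If $\eta_*\le\si^4$, then $\kappa_0:=\eta_0^2\sum_xx_1^2|M_{0x}|^2=\frac12g_0(1+O(\si^2))$.
\end{lem}

\begin{proof}
Near $E$ the level curves of $h$ are smooth. Their curvature is a nonvanishing multiple of $h\,(1-\cos p_1\cos p_2)$, so it is not zero. Write $M_{0x}$ as the Cauchy integral of the spectral density $\rho_x(e)$. This density is smooth near $E$, which gives the first claim. Energies away from $E$, cut off smoothly, contribute a rapidly decaying function of $x$. Near $E$, stationary phase gives
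\[
\rho_x(e)=|x|^{-1/2}\sum_\pm A_\pm(e)\,e^{i|x|\varphi_\pm(e)},
\]
with uniformly smooth $A_\pm,\varphi_\pm$ and $|\partial_e\varphi_\pm|\asymp1$. Taking $\varphi_\pm$ as the variable of integration shows that the Cauchy integral of each summand is uniformly bounded. This proves the pointwise bound. The $\ell^4$ bound follows from it and \eqref{CT}.

By Parseval's identity,
\[
\kappa_0=\int4\sin^2p_1\Big(\im\frac1{h-z_0}\Big)^2\frac{dp}{(2\pi)^2}=\frac b{2\eta_0}\int4\sin^2p_1\,d\nu_E+O(1).
\]
Since $\eta_0=\si^2b+\eta_*$, the last claim follows.

Let $\mu$ be the probability measure proportional to $|h(p)-z_0|^{-2}dp$, and put
\[
u(p)=\frac{h(p)-\re z_0}{\eta_0},\qquad \phi(p)=\frac{h(p+q)-h(p)}{\eta_0}.
\]
As $\si\to0$, the measure $\mu$ tends weakly to $\nu_E$, and the law of $u$ under $\mu$ tends to the Cauchy law.

The four functions $\cos p_j,\sin p_j$ are linearly independent on $\{h=E\}$. Indeed, reflections separate the sines from the rest, and $(\cos p_1,\cos p_2)$ traces a segment of a line that misses the origin. Now $\eta_0\phi$ is a linear combination of these functions, with coefficient vector of length $\asymp|q|$. So its mean square under $\mu$ is at least $c|q|^2$, while its supremum is $O(|q|)$. Hence
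\begin{equation}\label{nondeg}
\mu\big(|\phi|\ge c|q|/\eta_0\big)\ge c .
\end{equation}
Parseval's identity gives $1-\chi(q)=\frac12\int\phi^2/((u+\phi)^2+1)\,d\mu$. The lower bound follows from \eqref{nondeg} and the tightness of $u$.

The symbol of $M\circ M$ at $q$, divided by $\|M_0\|_2^2=\im M_{00}/\eta_0$, equals $\int(u+i)/(u+\phi-i)\,d\mu$. The integrand has norm one in $L^2(\mu)$. Suppose that the integral tends in modulus to $1$ along a sequence $\si\to0$, $q=q_\si$. Then, along a subsequence, $(u+\phi-i)/(u+i)$ tends in $\mu$-probability to a constant. So $\phi$ is tight, and \eqref{nondeg} gives $|q|=O(\eta_0)$. Then $\phi(p)+\phi(-p)=O(|q|^2/\eta_0)\to0$. Both $\mu$ and $u$ are even, so averaging over $\pm p$ shows that $(u-i)/(u+i)$ tends to a constant in probability. This contradicts the Cauchy limit.
\end{proof}

\subsection*{The reference kernel}

\begin{lem}\label{l:ref}
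The kernel of $\bP$ is symmetric and is $O(e^{-c|x-y|/\la})$. Moreover
\begin{gather}
|\bP(q)|\lesssim e^{-s}+(\la|q|)^{-2},\qquad 0\le\bL(q)\le\min(2,C\la^2|q|^2),\label{largeq}\\
\frac1{\bP(q)}=1+\frac{\kappa_0|q|^2}{2b\eta}\,(1+O(\si^2))\qquad\text{for }|q|\le\si^3 .\label{smallq}
\end{gather}
For $j=2,3,4$ we have eventually
\begin{equation}\label{trP}
\tr\bP^j=\frac{b\eta}{2\pi(j-1)\kappa_0}\,(1+O(\si^2)).
\end{equation}
Finally, for every $f$ (with zero sum in the second inequality),
\begin{equation}\label{quad}
\begin{aligned}
\ip{f,\bP f}&\le\tfrac1{100}\|f\|_2^2+C\ell\si^2\eta\|f\|_1^2,\\
\ip{f,\bL^{-1}f}&\le2\|f\|_2^2+C\ell\si^2\eta\|f\|_1^2 .
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Shifting the momentum by an imaginary vector of length $c\eta_0$ changes $|h-z_0|$ by at most a factor $2$. So the probability kernel with symbol $\chi$ has exponential moments at scale $1/\eta_0$. It has the symmetries of the square, and each coordinate has variance $\kappa_0/(\eta_0\im M_{00})$.

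The kernel $\bP$ is the law of a sum of a geometric number of such steps, with mean $e^s$. This gives the decay. Taylor expansion of $\chi$ in $1/\bP=1+e^s(1/\chi-1)$ gives \eqref{smallq}. The bounds \eqref{largeq} follow from the definition of $\bP$ and Lemma \ref{l:free}. For \eqref{trP}, combine these estimates with
\[
\int_{\mathbb R^2}\frac1{(1+D|q|^2)^{j}}\,\frac{dq}{(2\pi)^2}=\frac1{4\pi(j-1)D}.
\]

For $q\ne0$ we have
\[
\bP\le\bL^{-1}-1=\frac{e^{-s}\chi}{1-\chi}\le\frac1{100}+\frac{Ce^{-s}\chi^2}{1-\chi}.
\]
By Lemma \ref{l:free},
\[
\frac1N\sum_{q\ne0}\frac{\chi^2}{1-\chi}\lesssim\eta_0^2\|M_0\|_4^4+\frac{\eta_0^2}N\sum_{q\ne0}|q|^{-2}\lesssim\ell\eta_0^2 .
\]
So the operator with symbol $e^{-s}\chi^2/(1-\chi)$ on $q\ne0$ has entries $O(\ell\si^2\eta)$. The mode $q=0$ adds $\|f\|_1^2/N$ to the first inequality, which is smaller. This proves \eqref{quad}.
\end{proof}

\subsection*{A martingale inequality}

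The following is a continuous version of the matrix Freedman inequality \cite{Tr}.

\begin{lem}\label{l:mart}
A martingale $\cM$ of matrices of size at most $N$, started from $0$ and with noise $\Gamma$, satisfies $\|\cM_s\|\lesssim\ell^2\Gamma_s$ for all $s$, w.o.p.
\end{lem}

\begin{proof}
By Hermitian dilation we may assume that $\cM$ is Hermitian. For Hermitian $A$ and $T$, the second derivative of $\Tr e^A$ in the direction $T$ is at most $\Tr e^AT^2$. Consider the increment of $\cM$ from the start of a unit interval of $s$, and let $\Gamma$ denote the noise at the end of that interval. By It\^o's formula, for real $v$ the process
\[
e^{-Cv^2\Gamma^2s}\,\Tr\exp(v\cdot\text{increment})
\]
is a supermartingale there. Take $v=\pm c\ell/\Gamma$. The maximal inequality shows that the increment exceeds $\ell\,\Gamma$ in norm with probability at most $4Ne^{-c'\ell^2}$. Sum over the $O(\ell)$ unit intervals.
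\end{proof}

\end{document}
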